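\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{question}[equation]{Question}
\newtheorem{step}{Step}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\BPS}{\mathrm{BPS}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Tor}{\mathrm{Tor}}
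\newcommand{\delbar}{\bar\partial}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\newcommand{\ar}[1]{\llbracket #1\rrbracket}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\epsilon}{\varepsilon}

\title{Castelnuovo's bound for the BPS invariants\\ of symplectic $6$--manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Doan and Walpuski asked whether the Gopakumar--Vafa invariants $\BPS_{A,g}(X,\omega)$ of a closed symplectic $6$--manifold obey a Castelnuovo bound.
Zhang recently established such a bound for primitive Calabi--Yau classes.
This article answers the question for all classes:
$\BPS_{A,g}(X,\omega)=0$ whenever $g>\frac12(d-1)(d-2)$, where $d$ is the area of $A$ measured in a unit determined by the geometry of $X$.
If $X$ is projective, then $d$ is the degree of $A$, and there is an example in which the bound is attained in every degree.
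The main ingredient is a sharp vanishing theorem for the contribution of the multiple covers of a super-rigid curve.
\end{abstract}

\tableofcontents

\section{Introduction}

\emph{How large can the genus of a non-zero BPS invariant be, compared with the area of its homology class?}

Let $(X,\omega)$ be a closed symplectic $6$--manifold.
A non-zero class $A\in H_2(X,\Z)$ is \textbf{Calabi--Yau} if $c_1(A)=0$ and \textbf{Fano} if $c_1(A)>0$.
The BPS invariants of Calabi--Yau classes are defined from the Gromov--Witten invariants by the formula of Gopakumar and Vafa \cite{GV}:
\begin{equation}\label{Eq_GV}
  \sum_{A,g}\GW_{A,g}\,t^{2g-2}q^A
  =\sum_{A,g}\BPS_{A,g}\sum_{k=1}^\infty\frac1k\bigl(2\sin(kt/2)\bigr)^{2g-2}q^{kA}.
\end{equation}
For Fano classes there are analogous invariants $\BPS_{A,g}(X,\omega;\gamma_1,\ldots,\gamma_\Lambda)$, which depend on cohomological insertions; see \cite[Section 1.3]{DW1}.

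Doan and Walpuski \cite{DW1} proved that these numbers vanish for $g\gg1$ if $A$ is Fano, or Calabi--Yau and primitive.
They asked for a bound on $g$ in terms of $A$ and the geometry of $X$, in the spirit of Castelnuovo's bound for projective curves \cite[Question 1.14]{DW1}.
Together with Ionel they extended the vanishing to all Calabi--Yau classes \cite{DIW}.
That proof gives no estimate, and the question is raised there again.
Zhang \cite{Zh1,Zh2} has since shown that the genus of a simple pseudo-holomorphic curve is at most quadratic in its area.
This answers the question for primitive classes, whose BPS invariants count embedded curves.

If $A$ is divisible, then a bound for embedded curves does not suffice.
The multiple covers of an embedded curve contribute to the BPS invariants.
Their contribution depends on the almost complex structure, and it can be non-zero in a genus in which there is no embedded curve at all.
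The purpose of this article is to control these contributions.

\subsection{The Castelnuovo bound}

\begin{theorem}\label{Thm_Main}
There is a universal constant $c_0>0$ with the following property.
Let $(X,\omega)$ be a closed symplectic $6$--manifold and let $A\in H_2(X,\Z)$.
Define $d=d(A)$ in either of the following ways.
\begin{enumerate}
\item[(1)] Choose an almost complex structure $J_0$ compatible with $\omega$, and $r>0$ such that the associated metric has injectivity radius at least $r$ and curvature $|\mathrm{Rm}|\leq r^{-2}$. Set $d:=c_0\,\omega(A)/r^2$.
\item[(2)] If $X\subset\bP^n$ is a smooth projective threefold and $\omega$ is the restriction of the Fubini--Study form, let $d$ be the degree of $A$.
\end{enumerate}
If $A$ is a Calabi--Yau class, of any divisibility, then
\begin{equation*}
  \BPS_{A,g}(X,\omega)=0\qquad\text{for every}\qquad g>\tfrac12(d-1)(d-2).
\end{equation*}
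If $A$ is a Fano class, then the same holds for $\BPS_{A,g}(X,\omega;\gamma_1,\ldots,\gamma_\Lambda)$.
\end{theorem}

Case (1) applies to every closed symplectic $6$--manifold.
The following shows that its quadratic growth is optimal, and that the polynomial in case (2) cannot be lowered in any degree.

\begin{prop}\label{Prop_Sharp}
There are a smooth projective threefold $X\subset\bP^n$ and a Calabi--Yau class $\ell$ of degree one such that $\BPS_{d\ell,\frac12(d-1)(d-2)}(X,\omega)\neq0$ for every $d\geq1$.
\end{prop}

\begin{remark}
For primitive Calabi--Yau classes, case (1) is due to Zhang \cite{Zh1}, up to the form of the constant; his genus bound covers Fano classes as well.
For projective Calabi--Yau threefolds, vanishing theorems can be derived from genus bounds for subschemes through the Gromov--Witten/stable pairs correspondence \cite{Par2}.
In Picard number one this leads to finer bounds than case (2); see Liu and Ruan \cite{LR}, Liu \cite{Liu}, and Li, Liu, Perry, and Zhao \cite{LLPZ}.
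These methods are not available for general symplectic manifolds.
The proof of Theorem~\ref{Thm_Main} uses neither them nor \cite{DIW}.
In particular, it reproves the Gopakumar--Vafa finiteness conjecture without geometric measure theory.
\end{remark}

\subsection{Multiple covers}

An embedded pseudo-holomorphic curve $C$ in a Calabi--Yau class has a normal Cauchy--Riemann operator $\fd_C$.
We call an operator of this type a \textbf{local curve}.
If a local curve $\fd$ is super-rigid, then its multiple covers define numbers $\BPS_{m,h}(\fd)$, indexed by a degree $m$ and a genus $h$; see Section~\ref{Sec_Local}.
Section~\ref{Sec_Slope} assigns to every local curve a real number $\lambda(\fd)$, its \textbf{slope}.
If $\fd$ is complex linear, then $\lambda(\fd)$ is the maximal Harder--Narasimhan slope of the normal bundle.

\begin{theorem}\label{Thm_Local}
If $\fd$ is a super-rigid local curve of genus $g$, then
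\begin{equation*}
  \BPS_{m,h}(\fd)=0\qquad\text{whenever}\qquad 2h-2>m(2g-2)+m(m-1)\lambda(\fd).
\end{equation*}
\end{theorem}

This is sharp; see Remark~\ref{Rmk_LocalSharp}.
Observe that if $2g-2\leq d^2-3d$ and $\lambda(\fd)\leq d^2$, then the threshold is at most $(md)^2-3md$.
Thus Castelnuovo's polynomial is preserved by passing to multiple covers.

The proof of Theorem~\ref{Thm_Local} follows the strategy of Ionel and Parker \cite{IP}: deform $\fd$ to an operator whose contribution is known, and treat by induction the curves which split off on the way.
For an effective result, the genus and the slope of these curves have to be estimated.
Since the estimate is iterated, it must not lose a constant factor.
The next theorem achieves this.
In its statement, $J_\fd$ is the almost complex structure induced by $\fd$ on the total space of the normal bundle, and $B_r$ is the closed disc bundle of radius $r$.

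\begin{theorem}\label{Thm_Nearby}
Let $\fd$ be a local curve of genus $g$, let $m\in\N$, and let $\delta>0$.
If $J$ is sufficiently close to $J_\fd$ in $C^1(B_2)$, then every embedded $J$--holomorphic curve $C\subset B_1$ of degree $k\leq m$ satisfies
\begin{equation*}
  2g(C)-2\leq k(2g-2)+k(k-1)\lambda(\fd)+\delta
  \qquad\text{and}\qquad
  \lambda(\fd_C)\leq k^2\lambda(\fd)+\delta.
\end{equation*}
\end{theorem}

The constant $c_0$ in Theorem~\ref{Thm_Main} can be computed from the proof, but its optimal value is not determined here.
The following also remains open.

\begin{question}
Suppose that $[\omega]$ is integral.
Does Theorem~\ref{Thm_Main} hold for Calabi--Yau classes with $d$ a universal multiple of $\omega(A)$?
\end{question}

If $X$ is projective and $[\omega]=c_1(H)$ with $H$ ample, then it does:
$2K_X+122H$ is very ample by \cite{Dem}, so case (2) applies with $d=122\,\omega(A)$.

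\section{Local curves}\label{Sec_Local}

Throughout, a \textbf{$J$--curve} is a closed, connected, embedded $J$--holomorphic curve.
Stable maps have connected domain and are non-constant.
Hermitian inner products are linear in the first argument.

\subsection{Real Cauchy--Riemann operators}

\begin{definition}
A \textbf{local curve} of genus $g$ consists of a closed, connected Riemann surface $(\Sigma,j)$ of genus $g$, a complex vector bundle $\pi\colon N\to\Sigma$ of rank two and degree $2g-2$, and a real Cauchy--Riemann operator
\begin{equation*}
  \fd=\nabla^{0,1}+\fa\colon\Gamma(N)\to\Omega^{0,1}(\Sigma,N).
\end{equation*}
Here $\nabla$ is a unitary connection for some Hermitian metric on $N$, and $\fa\in\Omega^1(\Sigma,\mathrm{End}_\R N)$ satisfies $\fa(jv)=-i\fa(v)$.
The metric and $\nabla$ are not part of the data.
The local curve is \textbf{super-rigid} if $\varphi^*\fd$ is injective for every non-constant holomorphic map $\varphi$ from a closed, connected Riemann surface to $\Sigma$.
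\end{definition}

We denote a local curve by its operator.
Those with given $\Sigma$ and $N$ form a space of pairs $(j,\fd)$, which carries the $C^\infty$ topology.
The index of $\fd$ is zero.
Unique continuation has the following consequence.
\begin{equation}\label{Eq_UC}
\parbox{0.85\textwidth}{If $\kappa\in\ker\fd$ and $\zeta\in\ker\fd^*$ are non-zero, then there is a zeroth order term $a$, supported where $\kappa\neq0$, with $\inner{a\kappa}{\zeta}_{L^2}\neq0$.}
\end{equation}
A small multiple of such an $a$ lowers the dimension of the kernel.
Hence invertible operators are dense.

The real connection $\tilde\nabla:=\nabla+\fa$ induces a splitting
\begin{equation}\label{Eq_Splitting}
  TN\cong\pi^*T\Sigma\oplus\pi^*N,\qquad v=(v^T,v^N).
\end{equation}
The almost complex structure $J_\fd:=j\oplus i$ on $N$ depends only on $\fd$.
The projection $\pi$ is holomorphic, and the $J_\fd$--holomorphic lifts of a holomorphic map $\varphi$ are the elements of $\ker\varphi^*\fd$.
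There is a symplectic form $\omega_N$ on $B_2$ which tames $J_\fd$.
These facts are proved in \cite[Lemma 3.6]{DW2}.
The \textbf{degree} of a map to $N$ is the degree of its composition with $\pi$; the $\omega_N$--area is proportional to it.

If $C$ is a $J$--curve with $c_1([C])=0$ in an almost complex $6$--manifold, then its normal operator $\fd_C$ is a local curve.
If $\fd_C$ is invertible, then by the implicit function theorem $C$ \textbf{persists}: every $J'$ near $J$ has a unique $J'$--curve near $C$, and its normal operator is near $\fd_C$.

\begin{definition}
An almost complex structure $J$ on a $6$--manifold is \textbf{super-rigid} if every simple $J$--holomorphic map has non-negative index, those of index zero are embeddings with super-rigid normal operator, and any two of the latter have equal or disjoint images.
\end{definition}

\begin{theorem}[{Wendl \cite[Theorem A]{Wen}; see also \cite[Section 2]{DW2}}]\label{Thm_Wendl}
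Super-rigid almost complex structures are dense in the $C^\infty_{\mathrm{loc}}$ topology, both among all almost complex structures and among those compatible with a given symplectic form.
\end{theorem}

\subsection{Gromov--Witten contributions}

The following properties of the virtual fundamental class will be used; see \cite[Section 9]{Par1} and \cite[Sections 1 and 2]{IP}.
Let $J$ be a tamed almost complex structure on a $6$--manifold, and let $c_1(A)=0$.
Every compact, open subset of the moduli space of stable $J$--holomorphic maps of class $A$ and genus $h$ has a rational \textbf{contribution}.
It is additive, and it depends only on $J$ near the images of these maps.
For a compact, open subset of the moduli space over a path $(J_s)$, the contributions at both ends agree.
If the manifold is closed, then the whole moduli space contributes $\GW_{A,h}$.

Any collection of numbers $\GW_{k,h}$, indexed by degree and genus, defines numbers $\BPS_{m,h}$ by \eqref{Eq_GV}.
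The number $\BPS_{m,h}$ is a universal linear combination of the $\GW_{k,h'}$ with $k\mid m$ and $h'\leq h$.

\begin{definition}
Let $\fd$ be a local curve, let $J$ be tamed by $\omega_N$ on $B_2$, and fix $m$ and $h$.
For a stable map $u$ to $N$ set $\|u\|:=\max|u|$.
A number $r\in(0,1]$ is a \textbf{gap} for $J$ if no stable $J$--holomorphic map of degree at most $m$ and genus at most $h$ has $\|u\|=r$.
\end{definition}

By Gromov compactness, the condition that $r$ is a gap is open in $J$.
If it holds, then the maps with $\|u\|<r$ form a compact, open subset of the moduli space.
Their contributions define a number $\BPS_{m,h}(J,r)$, which is locally constant in $J$.
If $\fd$ is super-rigid, then every stable $J_\fd$--holomorphic map lies in the zero section.
In this case set
\begin{equation*}
  \BPS_{m,h}(\fd):=\BPS_{m,h}(J_\fd,1).
\end{equation*}

\begin{prop}\label{Prop_Dense}
Super-rigid local curves are dense, and $\BPS_{m,h}$ is a locally constant function on the set of super-rigid local curves.
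\end{prop}

\begin{proof}
If $\fd$ is invertible, then the zero section persists under a small perturbation of $J_\fd$ to a super-rigid $J$.
Its normal operator is then super-rigid and close to $\fd$.
The second assertion holds because $\BPS_{m,h}(J,1)$ is locally constant in $J$.
\end{proof}

\begin{prop}\label{Prop_Decomposition}
If $J$ is a super-rigid almost complex structure compatible with a closed symplectic $6$--manifold $(X,\omega)$ and $A$ is a Calabi--Yau class, then
\begin{equation*}
  \BPS_{A,h}(X,\omega)=\sum_{n[C]=A}\BPS_{n,h}(\fd_C).
\end{equation*}
The sum runs over $n\in\N$ and $J$--curves $C$, and has finitely many non-zero terms.
Likewise, if $J$ is a super-rigid almost complex structure on $N$ with gap $r$, then $\BPS_{m,h}(J,r)$ is the sum of $\BPS_{n,h}(\fd_C)$ over the $J$--curves $C$ with $\|C\|<r$ and $n\deg C=m$.
\end{prop}

\begin{proof}
Let $u$ be a stable map in a Calabi--Yau class.
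The simple maps underlying its non-constant components have non-negative index; hence they all have index zero.
Since the image of $u$ is connected, it is a single $J$--curve $C$.

Identify a neighborhood of $C$ with a disc bundle in its normal bundle, and denote by $J_s$ the pullback of $J$ under multiplication by $s>0$.
As $s\to0$, $J_s$ converges smoothly to $J_{\fd_C}$ \cite[Lemma 3.10]{DW2}.
Fix bounds on the degree and the genus.
Since $1$ is a gap for $J_{\fd_C}$, there is an $s_0>0$ such that $1$ is a gap for all $J_s$ with $s\leq s_0$.
Therefore, no stable $J$--holomorphic map within these bounds has $0<\|u\|\leq s_0$.
Thus the maps with image $C$ form an open and closed subset of the moduli space.
By deformation invariance, they contribute the same as the stable maps for $J_{\fd_C}$.
By compactness, finitely many $C$ occur in each class and genus.
The assertions follow because \eqref{Eq_GV} is linear.
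\end{proof}

\subsection{Elementary curves}

Let $L$ be a holomorphic line bundle with $L^2\cong K_\Sigma$.
Choose a Hermitian metric on $L$ and an area form $\sigma$ on $\Sigma$.
Denote by $\mathfrak{r}\colon L\to\Lambda^{0,1}\otimes L$ the anti-linear map with $\xi\cdot\mathfrak{r}\xi=|\xi|^2\sigma$.
For $\epsilon>0$ we call
\begin{equation*}
  \fd_\epsilon:=(\delbar+\epsilon\mathfrak{r})\oplus(\delbar+\epsilon\mathfrak{r})\quad\text{on}\quad L\oplus L
\end{equation*}
an \textbf{elementary curve}.
It is super-rigid, by an argument of Lee and Parker \cite{LP}.
Indeed, if $\xi\in\ker\varphi^*(\delbar+\epsilon\mathfrak{r})$, then $\xi^2$ defines a $(1,0)$--form whose exterior derivative is $-2\epsilon|\xi|^2\varphi^*\sigma$.
Hence $\xi=0$ by Stokes' theorem.

\begin{theorem}[{Ionel and Parker \cite[Section 3]{IP}, based on Bryan and Pandharipande \cite{BP}}]\label{Thm_Elementary}
The Gromov--Witten series of an elementary curve of genus $g$ is
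\begin{equation*}
  \log\Bigl(1+\sum_{m\geq1}q^m\sum_{\mu\vdash m}\prod_{\square\in\mu}\bigl(2\sin(h(\square)t/2)\bigr)^{2g-2}\Bigr).
\end{equation*}
Here $h(\square)$ is the hook length of the box $\square$ of the partition $\mu$.
If $g=0$, then the only non-zero BPS number is $\BPS_{1,0}=1$.
\end{theorem}

\begin{prop}\label{Prop_Elementary}
If $2h-2>m(m+1)(g-1)$, then $\BPS_{m,h}(\fd_\epsilon)=0$.
\end{prop}

\begin{proof}
This is clear for $g=0$. Let $g\geq1$.
The function $y_k:=(2\sin(kt/2))^2$ is a polynomial of degree $k$ in $y:=y_1$.
The sum of the hook lengths of $\mu\vdash m$ equals $m$ plus the number of pairs of boxes which share a row or a column.
Hence it is at most $m(m+1)/2$.
The function $D(m):=(g-1)m(m+1)/2$ is superadditive.
Therefore, the coefficient of $q^m$ in the logarithm is a polynomial in $y$ of degree at most $D(m)$.
By \eqref{Eq_GV} this coefficient equals
\begin{equation*}
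  \sum_{k\mid m}\frac1kP_{m/k}(y_k)\qquad\text{with}\qquad P_n(y):=\sum_h\BPS_{n,h}(\fd_\epsilon)\,y^{h-1}.
\end{equation*}
Since $kD(m/k)\leq D(m)$, induction shows that $P_m$ is a polynomial of degree at most $D(m)$.
\end{proof}

\begin{remark}\label{Rmk_LocalSharp}
For $g,m\geq2$ only the partitions $(m)$ and $(1^m)$ contribute to the coefficient of $y^{D(m)}$, and they contribute equally.
Hence $\BPS_{m,D(m)+1}(\fd_\epsilon)=\pm2$.
By Proposition~\ref{Prop_SlopeHolomorphic} below, $\lambda(\fd_\epsilon)\to g-1$ as $\epsilon\to0$.
Therefore, Theorem~\ref{Thm_Local} is sharp.
\end{remark}

\section{The slope of a local curve}\label{Sec_Slope}

\subsection{Angular forms}

For a complex-valued $1$--form $u$ set $\ar{u}:=\frac i2u\wedge\bar u=\operatorname{Re}u\wedge\operatorname{Im}u$.
On an almost complex manifold
\begin{equation}\label{Eq_Types}
  \ar{u}(v,Jv)=|u^{1,0}(v)|^2-|u^{0,1}(v)|^2.
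\end{equation}
Let $s$ be a nowhere-vanishing section of a Hermitian vector bundle with a unitary connection $\nabla$ of curvature $F$.
Its \textbf{angular form} is
\begin{equation*}
  \vartheta(s):=\frac1{2\pi}\frac{\operatorname{Im}\inner{\nabla s}{s}}{|s|^2}.
\end{equation*}
If $(f_a)$ is a unitary frame of $s^\perp$, then
\begin{equation}\label{Eq_Angular}
  \rd\vartheta(s)=\frac1\pi\sum_a\frac{\ar{\inner{\nabla s}{f_a}}}{|s|^2}-\frac i{2\pi}\frac{\inner{Fs}{s}}{|s|^2}.
\end{equation}
This form depends only on the line bundle $\C s$, and it is a first Chern form of its dual.

\subsection{Definition and deformations}

\begin{definition}\label{Def_Slope}
Let $\fd$ be a local curve.
A $2$--form $\nu$ on $\Sigma$ \textbf{dominates} $\fd$ if there are a Hermitian metric and a unitary connection $\nabla$ on $N$ such that, with $\fa=\fd-\nabla^{0,1}$,
\begin{equation*}
  \nu(v,jv)>\frac i{2\pi}\inner{F(v,jv)f_1}{f_1}+\frac1\pi|\inner{\fa(v)f_1}{f_2}|^2
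\end{equation*}
for every non-zero $v\in T\Sigma$ and every unitary frame $(f_1,f_2)$ of the corresponding fiber of $N$.
The \textbf{slope} $\lambda(\fd)$ is the infimum of $\int_\Sigma\nu$ over all such $\nu$.
\end{definition}

Domination is an open condition on $(j,\fd)$.
Hence $\lambda$ is upper semi-continuous.
Taking the trace of $F$ shows that $\lambda(\fd)\geq\frac12\deg N=g-1$.

\begin{prop}\label{Prop_SlopeHolomorphic}
If $\fd=\delbar$ is complex linear, then $\lambda(\delbar)$ is the maximum of $g-1$ and the degrees of the holomorphic line subbundles of $N$.
\end{prop}

\begin{proof}
Let $\ell$ be a holomorphic line subbundle with local unit section $f_1$.
Then $\inner{\nabla f_1}{f_2}^{0,1}=-\inner{\fa f_1}{f_2}$.
By \eqref{Eq_Types} and \eqref{Eq_Angular}, $-\rd\vartheta(f_1)<\nu$ for every dominating $\nu$.
Hence $\deg\ell\leq\lambda(\delbar)$.

If $N$ is stable, then it has a projectively flat Chern connection \cite{NS}; thus $\lambda(\delbar)\leq g-1$.
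Otherwise, let $\ell$ be a line subbundle of maximal degree, so that $\deg\ell\geq\deg N/\ell$.
Choose a smooth splitting $N=\ell\oplus N/\ell$ and let $\nabla$ be the sum of Chern connections of constant curvature.
Then $\fa$ is the extension form.
It can be made arbitrarily small by scaling the metric on $\ell$.
Hence $\lambda(\delbar)\leq\deg\ell$.
\end{proof}

\begin{prop}\label{Prop_Path}
If $\lambda(\fd)<\lambda$, then $\fd$ can be joined to an elementary curve by a path of local curves of slope less than $\lambda$, along which $j$ is constant.
\end{prop}

\begin{proof}
Write $\fd=\delbar_0+\mathfrak{n}$ with $\delbar_0$ complex linear and $\mathfrak{n}$ anti-linear.
Replacing $f_1$ by $if_1$ in Definition~\ref{Def_Slope} shows that a form which dominates $\delbar_0+\mathfrak{n}$ also dominates $\delbar_0-\mathfrak{n}$, with the same metric and connection.
By convexity it dominates $\delbar_0+s\mathfrak{n}$ for $s\in[0,1]$.

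Identify $N$ smoothly with $L\oplus L$, and denote the resulting holomorphic structure by $\delbar_1$.
Its slope is $g-1<\lambda$.
The operators $(1-z)\delbar_0+z\delbar_1$ define a holomorphic family of bundles $(N_z)_{z\in\C}$.
By Proposition~\ref{Prop_SlopeHolomorphic}, $N_z$ has slope at least $\lambda$ if and only if $H^0(N_z\otimes M^{-1})\neq0$ for some $M\in\mathrm{Pic}^{\lceil\lambda\rceil}(\Sigma)$.
The set of such pairs $(z,M)$ is analytic by Grauert's semi-continuity theorem.
By Remmert's proper mapping theorem, so is its projection to $\C$.
This projection contains neither $0$ nor $1$; hence it is discrete, and there is a path from $0$ to $1$ avoiding it.
Finally, $\lambda(\fd_\epsilon)<\lambda$ for all small $\epsilon$ by upper semi-continuity.
\end{proof}

\subsection{The slope of an embedded curve}

Let $(Y,J_0)$ be an almost complex $6$--manifold.
If $J$ is close to $J_0$, then
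\begin{equation}\label{Eq_T}
  T:=\tfrac12(1-J_0J)
\end{equation}
is an automorphism of $TY$ with $TJ=J_0T$ and $\|T-1\|_{C^1}\leq c\|J-J_0\|_{C^1}$ over compact subsets.

Let $\nabla$ be a unitary connection on $(TY,J_0)$ for some Hermitian metric.
Denote its curvature by $F$ and its torsion by $\Tor$, and set
\begin{equation*}
  \ft(v)\xi:=\tfrac12\bigl(\Tor(\xi,v)+J_0\Tor(\xi,J_0v)\bigr).
\end{equation*}
Along a $J_0$--curve, the linearization of the Cauchy--Riemann equation is $\nabla^{0,1}+\ft$.

\begin{prop}\label{Prop_SlopeEmbedded}
Let $K\subset Y$ be compact.
Let $\varpi$ be a $2$--form such that, over $K$,
\begin{equation}\label{Eq_Planes}
  \varpi(v,J_0v)>\sum_{k=0}^1\Bigl(\frac i{2\pi}\inner{F(v,J_0v)f_k}{f_k}+\frac1\pi|\inner{\ft(v)f_k}{f_2}|^2\Bigr)
\end{equation}
for every unitary frame $(f_0,f_1,f_2)$ and every non-zero $v\in\C f_0$.
If $J$ is sufficiently $C^1$--close to $J_0$, then every $J$--curve $C\subset K$ with $c_1([C])=0$ satisfies
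\begin{equation*}
  \lambda(\fd_C)\leq2g(C)-2+\int_C\varpi.
\end{equation*}
\end{prop}

\begin{proof}
Pull back the metric and the connection by $T$.
This conjugates the curvature and changes the torsion by $O(\|J-J_0\|_{C^1})$.
Hence \eqref{Eq_Planes} continues to hold for $J$, and we may assume that $J=J_0$.

Equip $TC^\perp$ with the projected connection, and denote its curvature by $F^\perp$.
The zeroth order term of $\fd_C$ is the projection of $\ft$.
Let $(f_0,f_1,f_2)$ be a local unitary frame with $f_0\in TC$, and set $\theta_k:=\inner{\nabla f_0}{f_k}$.
Apply \eqref{Eq_Angular} to $f_1$, once in $TY$ and once in $TC^\perp$, and then to $f_0$.
This gives
\begin{equation*}
  \frac i{2\pi}\inner{F^\perp f_1}{f_1}
  =\frac i{2\pi}\inner{Ff_1}{f_1}+\frac{\ar{\theta_1}}\pi
  =\frac i{2\pi}\sum_{k=0}^1\inner{Ff_k}{f_k}+\rd\vartheta(f_0)-\frac{\ar{\theta_2}}\pi.
\end{equation*}
The operator $\nabla^{0,1}+\ft$ preserves $TC$; hence $\theta_2^{0,1}=-\inner{\ft f_0}{f_2}$.
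By \eqref{Eq_Types} and \eqref{Eq_Planes}, the form $\varpi+\rd\vartheta(f_0)$ dominates $\fd_C$.
Finally, $\int_C\rd\vartheta(f_0)=2g(C)-2$.
\end{proof}

\section{The blow-up of the diagonal}\label{Sec_BlowUp}

This section turns positive $4$--forms on the blow-up of $Y\times Y$ into genus bounds.
The form $\Omega$ below, and the idea of integrating its square over $C\times C$, appear in Zhang's work \cite{Zh1}.
The sharp bounds require other $4$--forms, as well as a stability statement for them.

\subsection{Product planes}

Let $(Y,J_0)$ be an almost complex manifold with a Hermitian metric and a unitary connection $\nabla$.
All estimates are understood over a fixed compact subset.

\begin{definition}
A \textbf{difference map} is a smooth map $(x,y)\mapsto w(x,y)\in T_xY$, defined near the diagonal of $Y\times Y$, which vanishes precisely on the diagonal and has derivative $(v_1,v_2)\mapsto v_1-v_2$ there.
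The associated \textbf{blow-up} $Z\to Y\times Y$ is the smooth manifold obtained by replacing the domain of $w$ with
\begin{equation*}
  \{(x,y,\ell):\ell\in\bP(T_xY),\ w(x,y)\in\ell\}.
\end{equation*}
Its exceptional divisor is denoted by $E$, and the dual class by $[E]\in H^2(Z)$.
\end{definition}

Denote $J_0\oplus J_0$ by $J_0$ as well.
Since $\nabla w$ is complex linear on the diagonal,
\begin{equation}\label{Eq_AlmostHolomorphic}
  |\nabla_{J_0V}w-J_0\nabla_Vw|\leq c|w||V|.
\end{equation}
Fix a Riemannian metric on $Z$.
Near $E$ its norm $|V|_Z$ is uniformly equivalent to $|V|+|(\nabla_Vw)^\perp|/|w|$, where $\perp$ denotes the projection to $w^\perp$.

\begin{definition}
A \textbf{product plane} is a subspace $\C v_1\oplus\C v_2\subset T_xY\oplus T_yY$ with $x\neq y$ and $v_1,v_2\neq0$.
It carries the complex orientation and the volume form $\vol_Z$ induced by $Z$.
A $4$--form $\Theta$ on $Z$ is \textbf{positive} if there is a constant $c>0$ such that $\Theta\geq c^{-1}\vol_Z$ on every product plane.
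\end{definition}

Let $\chi$ be a cut-off function which equals one near zero and has small support.
The form $\rd(\chi(|w|)\vartheta(w))$ extends smoothly to $Z$ and represents $-[E]$.
If $\omega$ is a symplectic form taming $J_0$, denote its two pullbacks to $Z$ by $\omega_1$ and $\omega_2$, and set
\begin{equation*}
  \Omega:=\Lambda(\omega_1+\omega_2)+\rd\bigl(\chi(|w|)\vartheta(w)\bigr).
\end{equation*}

\begin{prop}\label{Prop_Omega}
If $\Lambda$ is sufficiently large, then $\Omega(V,J_0V)\geq c^{-1}|V|_Z^2$ off $E$, and $\Omega^2$ is positive.
The threshold for $\Lambda$ depends only on $\chi$, the taming constant of $\omega$, the constant in \eqref{Eq_AlmostHolomorphic}, and bounds for $\nabla w$ and the curvature.
\end{prop}

\begin{proof}
By \eqref{Eq_Angular} and \eqref{Eq_AlmostHolomorphic},
\begin{equation*}
  \rd\vartheta(w)(V,J_0V)\geq\frac{|(\nabla_Vw)^\perp|^2}{2\pi|w|^2}-c|V|^2.
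\end{equation*}
The form $\rd\chi\wedge\vartheta(w)$ is bounded, because $|w|$ is bounded below on its support.
This proves the first inequality.
On a complex plane, $\Omega^2=(\Omega^{1,1})^2+2\Omega^{2,0}\wedge\Omega^{0,2}\geq(\Omega^{1,1})^2$.
By \eqref{Eq_AlmostHolomorphic}, $J_0$ is bounded with respect to $|\cdot|_Z$.
Hence $\Omega^2$ is positive.
\end{proof}

\subsection{Lifting products of curves}

\begin{prop}\label{Prop_Lift}
Let $K\subset Y$ be compact, and let $\Theta$ be a closed, positive $4$--form on the part of $Z$ over a neighborhood of $K\times K$.
If $J$ is sufficiently $C^1$--close to $J_0$, then for every $J$--curve $C\subset K$ there is a Lipschitz map $\iota\colon C\times C\to Z$ such that:
\begin{enumerate}
\item[(1)] its projection to $Y\times Y$ is homotopic to the inclusion,
\item[(2)] $\iota^*[E]$ is the class $[\Delta_C]$ of the diagonal, and
\item[(3)] $\int_{C\times C}\iota^*\Theta>0$.
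\end{enumerate}
\end{prop}

\begin{proof}
Set $\epsilon:=\|J-J_0\|_{C^1}$ and let $T$ be as in \eqref{Eq_T}.
Define $\Psi(x,y):=(x,y')$ by
\begin{equation*}
  w(x,y')=w+\chi(|w|)(T_x-1)w,\qquad w=w(x,y),
\end{equation*}
and by $y'=y$ off the domain of $w$.
This map is $O(\epsilon)$--close to the identity in $C^1$, and it preserves the complement of the diagonal.

Let $u$ be a holomorphic parametrization of a disc in $C$.
Since $T\circ\rd u$ is complex linear with respect to $J_0$, Taylor's theorem gives
\begin{equation*}
  T\,w(u(z_1),u(z_2))=(z_1-z_2)\,s(z_1,z_2)
\end{equation*}
near the diagonal, with $s$ Lipschitz and nowhere zero.
Therefore, $\Psi|_{C\times C}$ lifts to a Lipschitz map $\iota$, and (1) and (2) hold.

To prove (3), denote by $P_{ab}$ the parallel transport from $b$ to $a$ along the short geodesic.
Set $M(v_1,v_2):=(T_xv_1,P_{y'y}T_yv_2)$.
This maps the tangent planes of $C\times C$ off the diagonal complex linearly onto product planes for $J_0$.
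Evidently, $|\rd\Psi V-MV|\leq c\epsilon|V|$.
Near the diagonal write
\begin{equation*}
  \nabla_Vw=v_1-P_{xy}v_2+R(x,y)V,
\end{equation*}
where $R$ is smooth and vanishes on the diagonal.
We have $|y-y'|\leq c\epsilon|w|$ and $|T_xP_{xy}-P_{xy}T_y|\leq c\epsilon|w|$.
Hence, at the point $(x,y')$,
\begin{equation*}
  \nabla_{\rd\Psi V}w=T_x\nabla_Vw+O(\epsilon|w||V|)=\nabla_{MV}w+O(\epsilon|w||V|).
\end{equation*}
It follows that $|\rd\Psi V-MV|_Z\leq c\epsilon|MV|_Z$.
Thus every oriented tangent plane of $\iota$ off the diagonal is within angle $O(\epsilon)$ of a product plane.
The constants do not depend on $C$.
Since $\Theta$ is bounded and positive, $\iota^*\Theta>0$ off the diagonal if $\epsilon$ is small.
\end{proof}

The integral in (3) is determined by (1) and (2) if $[\Theta]$ is a polynomial in $[E]$ and classes pulled back from $Y\times Y$.
Recall that $[\Delta_C]^2=2-2g(C)$.
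For example, with $a:=\int_C\omega$,
\begin{equation}\label{Eq_OmegaSquared}
  \int_{C\times C}\iota^*\Omega^2=2\Lambda^2a^2-4\Lambda a+2-2g(C)\leq2\Lambda^2a^2+2.
\end{equation}

\section{Curves near a local curve}\label{Sec_Nearby}

The purpose of this section is to prove Theorem~\ref{Thm_Nearby}.
If $J=J_\fd$ and $\fd$ is complex linear, then the genus bound follows from counting the zeros of the discriminant of $C\to\Sigma$.
In general, $C\to\Sigma$ is not a branched cover, and the discriminant has to be replaced by a $4$--form.

Throughout, fix $\lambda>\lambda(\fd)$ and a form $\nu$ with $\int_\Sigma\nu=\lambda$ which dominates $\fd=\nabla^{0,1}+\fa$.
Fix a conformal metric on $\Sigma$.
Equip $TN$ with the metric and the connection obtained from \eqref{Eq_Splitting}, using the Levi-Civita connection on $T\Sigma$ and $\nabla$ on $N$.
All estimates take place over $B_2$.
Constants $c>1$ depend only on these data and may change from line to line.

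\subsection{The discriminant form}

For $x,y\in N$ with $\pi x$ close to $\pi y$ set
\begin{equation*}
  w_T:=-\exp_{\pi x}^{-1}(\pi y)\qquad\text{and}\qquad w_N:=x-\tilde Py.
\end{equation*}
Here $\tilde P$ is the parallel transport of $\tilde\nabla$ along the short geodesic from $\pi y$ to $\pi x$.
Then $w=(w_T,w_N)$ is a difference map.
Identify the fibers over $\pi y$ with those over $\pi x$ by unitary parallel transport.
For $V=(v_1,v_2)$,
\begin{equation}\label{Eq_Derivatives}
\begin{split}
  \nabla_Vw_T&=v_1^T-v_2^T+O(|w_T||V|),\\
  \nabla_Vw_N&=v_1^N-v_2^N-\fa(v_1^T)w_N+O(|w_T||V|).
\end{split}
\end{equation}
Let $Z$ be the associated blow-up.
Denote by $[\Delta_\Sigma]\in H^2(Z)$ the pullback of the class of the diagonal in $\Sigma\times\Sigma$.
Denote by $[\mathrm{pt}]\in H^2(Z)$ the pullback of the class of a point in the first factor $\Sigma$.

\begin{lemma}\label{Lem_Discriminant}
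For every $\delta>0$ there is a closed $4$--form $\Theta$ on the part of $Z$ over $B_2\times B_2$ such that $\Theta\geq-\delta\,\vol_Z$ on every product plane and
\begin{equation*}
  [\Theta]=([\Delta_\Sigma]-[E])\cup(\lambda[\mathrm{pt}]-[E]).
\end{equation*}
\end{lemma}

\begin{proof}
\setcounter{step}{0}
\begin{step}
Construction of $\Theta$.
\end{step}

Let $\eta\in(0,1)$ be small.
Choose a smooth function $\chi\colon[0,\infty)\to[0,1]$ with $\chi(0)=1$ and support in $[0,\eta^2]$ such that $\rho(s):=-s\chi'(s)$ satisfies
\begin{equation}\label{Eq_CutOff}
  s\chi(s)/\eta\leq\rho(s)\leq2\eta.
\end{equation}
For example, take $\chi(s)=e^{-s/\eta}\chi_1(s)$, where $\chi_1$ is a logarithmic cut-off function with $0\leq-s\chi_1'(s)\leq\eta$.

Let $U\subset Z$ be the open subset of those $(x,y,\ell)$ for which $\ell$ projects isomorphically onto a line $\ell_N\subset N_{\pi x}$.
Over $U$, the line $\ell$ is the graph of a section $\tau$ of $\mathrm{Hom}(\ell_N,\pi^*T\Sigma)$.
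Its norm is
\begin{equation*}
  t:=|w_T|/|w_N|.
\end{equation*}
Set
\begin{equation*}
  \alpha:=-\rd\bigl(\chi(t^2)(\vartheta(w_T)-\vartheta(w_N))\bigr)
  \qquad\text{and}\qquad
  \beta:=\nu+\rd\vartheta(w_N),
\end{equation*}
with $\nu$ pulled back from the first factor.
Both forms extend smoothly to $U$.

The form $\alpha$ is the pullback of a Thom form by $\tau$, and it extends by zero to $Z$.
The zero divisor of $w_T$ is the sum of $E$ and the zero divisor of $\tau$.
Hence $[\alpha]=[\Delta_\Sigma]-[E]$.
The section $w$ of $\ell\cong\ell_N$ vanishes transversely along $E$.
Hence $\beta$ represents the restriction of $\lambda[\mathrm{pt}]-[E]$ to $U$.
Therefore, $\Theta:=\alpha\wedge\beta$ has the asserted class.

It remains to prove that $\Theta\geq-c\eta\,\vol_Z$ on product planes, with $c$ independent of $\eta$.
By continuity we may assume that $0<t\leq\eta$.

\begin{step}
The restriction of $\Theta$ to a product plane.
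\end{step}

Set $r:=|w_N|\leq c$, $f_0:=w_T/|w_T|$, and $f_1:=w_N/r$.
Complete $f_1$ to a unitary frame $(f_1,f_2)$ of $N_{\pi x}$.
Let $v_1$ and $v_2$ be unit vectors, and denote the components of $v_k$ in the frame $(f_0,f_1,f_2)$ by $v_{k0},v_{k1},v_{k2}$.
Identify the product plane with $\C^2$ via $(\zeta_1,\zeta_2)\mapsto(\zeta_1v_1,\zeta_2v_2)$, and identify forms of top degree with numbers.
For complex linear forms $a,b,b'$ on $\C^2$,
\begin{equation}\label{Eq_Pluecker}
  \ar a\wedge\ar b=|a\wedge b|^2
  \qquad\text{and}\qquad
  (b\wedge b')\,a+(b'\wedge a)\,b+(a\wedge b)\,b'=0.
\end{equation}
Define complex linear forms
\begin{equation*}
  z:=v_{10}\zeta_1,\quad
  p:=\frac{v_{12}\zeta_1-v_{22}\zeta_2}r,\quad
  q:=\frac{(v_{10}-tv_{11})\zeta_1-(v_{20}-tv_{21})\zeta_2}r,
\end{equation*}
and set $Q:=q/t$ and $n:=\inner{\fa(f_0)f_1}{f_2}$.
By \eqref{Eq_Derivatives},
\begin{align*}
  \hat p&:=\frac{\inner{\nabla w_N}{f_2}}r=p-n\bar z+O(t),\\
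  \hat Q&:=\frac{\inner{\nabla w_T}{f_0}}{tr}-\frac{\inner{\nabla w_N}{f_1}}r=Q+O(1).
\end{align*}
The error terms are real linear forms.
Observe that $\hat Q=\rd\log t+2\pi i(\vartheta(w_T)-\vartheta(w_N))$.
Therefore, by \eqref{Eq_Angular},
\begin{equation*}
  \alpha=\frac\rho\pi\ar{\hat Q}+\chi\Bigl(\frac1\pi\ar{\hat p}+\mu'\ar z\Bigr)
  \qquad\text{and}\qquad
  \beta=\frac1\pi\ar{\hat p}+\mu\ar z.
\end{equation*}
Here $\rho$ and $\chi$ are evaluated at $t^2$, and $\mu$ and $\mu'$ are bounded.
Since $\nu$ dominates $\fd$,
\begin{equation}\label{Eq_Mu}
  \mu\geq|n|^2/\pi+c^{-1}.
\end{equation}
Consequently,
\begin{equation}\label{Eq_Theta}
  \Theta=\frac\rho\pi\ar{\hat Q}\wedge\beta+\frac{\chi(\mu+\mu')}\pi\ar{\hat p}\wedge\ar z.
\end{equation}

Set
\begin{equation*}
  R:=1+|p|+|q|\qquad\text{and}\qquad S:=|Q\wedge p|+|Q\wedge z|.
\end{equation*}
Up to bounded factors, the components of $(\nabla w)^\perp/|w|$ are $\hat p$ and $t\hat Q$.
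These differ from $p$ and $q$ by bounded forms.
Hence $\vol_Z\geq c^{-1}R^2$.

\begin{step}
$\ar{\hat Q}\wedge\beta\geq c^{-1}S^2-cR^2$.
\end{step}

Write $\hat p=p'+\overline{z'}$ with complex linear forms $p'=p+O(t)$ and $z'=-\bar nz+O(t)$.
Then
\begin{equation*}
  \ar{\hat p}=\ar{p'}-\ar{z'}+\tfrac i2\bigl(p'\wedge z'+\overline{z'}\wedge\overline{p'}\bigr).
\end{equation*}
Since $t|Q|=|q|$, it follows from \eqref{Eq_Mu} that
\begin{equation*}
  \ar Q\wedge\beta=\frac1\pi\bigl(|Q\wedge p'|^2-|Q\wedge z'|^2\bigr)+\mu|Q\wedge z|^2\geq c^{-1}S^2-cR^2.
\end{equation*}
Moreover, $|Q\wedge p'|+|Q\wedge z'|\leq c(S+R)$.
By \eqref{Eq_Pluecker},
\begin{equation*}
  |Q||z'\wedge p'|\leq|z'||Q\wedge p'|+|p'||Q\wedge z'|.
\end{equation*}
As $Q\wedge p'\wedge z'=0$, the $3$--form $Q\wedge\beta$ satisfies $|Q\wedge\beta|\leq c(S+R)R$.
Also $|\beta|\leq cR^2$.
Since $\hat Q-Q$ is bounded,
\begin{equation*}
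  \bigl|(\ar{\hat Q}-\ar Q)\wedge\beta\bigr|\leq c|Q\wedge\beta|+c|\beta|\leq c(S+R)R.
\end{equation*}
The assertion follows from Young's inequality.

\begin{step}
$|\ar{\hat p}\wedge\ar z|\leq ctR(S+R)$.
\end{step}

The left-hand side equals $\bigl||p'\wedge z|^2-|z'\wedge z|^2\bigr|$, which is at most $2|p\wedge z|^2+ct^2$.
Evaluate the second identity in \eqref{Eq_Pluecker} for $q,p,z$ on the vector $(1,0)$ and multiply by $r$.
This gives
\begin{equation*}
  |p\wedge z|\,|v_{10}-tv_{11}|\leq r|q\wedge p|+|q\wedge z|\leq ctS.
\end{equation*}
Since $|z|=|v_{10}|$ and $|p\wedge z|\leq|p||z|\leq R$, it follows that $|p\wedge z||z|\leq ct(S+R)$.
Hence $|p\wedge z|^2\leq ctR(S+R)$.

\begin{step}
Conclusion of the proof.
\end{step}

By \eqref{Eq_Theta} and the preceding two steps,
\begin{equation*}
  \Theta\geq c^{-1}\rho S^2-c\chi tRS-c(\rho+t)R^2.
\end{equation*}
By \eqref{Eq_CutOff}, $\rho\geq\chi t^2/\eta$.
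Young's inequality therefore bounds the sum of the first two terms below by $-c\eta R^2$.
Since $\rho\leq2\eta$ and $t\leq\eta$, we obtain $\Theta\geq-c\eta R^2\geq-c\eta\,\vol_Z$.
\end{proof}

\subsection{Stretching the base}

Denote by $\kappa_\Sigma$ the Chern form of $T\Sigma$, so that $\int_\Sigma\kappa_\Sigma=2-2g$.

\begin{lemma}\label{Lem_Stretch}
For every $\delta>0$ there is a Hermitian metric on $TN$, parallel for the above connection, such that \eqref{Eq_Planes} holds over $B_2$ with $\varpi=\pi^*(\kappa_\Sigma+\nu)+\delta\omega_N$.
\end{lemma}

\begin{proof}
For $s\in(0,1)$ consider the metric $|v^T|^2+s^2|v^N|^2$.
All norms below refer to the metric with $s=1$.

Let $X$ be a vector field on $\Sigma$ and let $\xi$ be a section of $N$.
The bracket of the horizontal lift of $X$ with the vertical lift of $\xi$ is the vertical lift of $\tilde\nabla_X\xi$.
Therefore, the torsion is vertical, vanishes on pairs of vertical vectors, and
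\begin{equation*}
  \ft(v)\xi=\fa(v^T)\xi^N+O(|\xi^T||v|).
\end{equation*}

A unitary frame for the stretched metric has the form $f_k=(t_k,n_k/s)$, where the $(t_k,n_k)$ form a unitary frame for $s=1$.
Up to an error $O(s|v|^2)$, the right-hand side of \eqref{Eq_Planes} is
\begin{equation*}
  \sum_{k=0}^1\Bigl(|t_k|^2\kappa_\Sigma(v^T,jv^T)+\frac i{2\pi}\inner{F(v^T,jv^T)n_k}{n_k}+\frac1\pi|\inner{\fa(v^T)n_k}{n_2}|^2\Bigr),
\end{equation*}
where $F$ now denotes the curvature of $N$.
Unitarity implies that $|t_1|^2+|t_2|^2=1-|t_0|^2=|n_0|^2$.
Hence $(n_1,n_2)$ is within distance $O(|n_0|)$ of a unitary frame of $N$.
Since $\nu$ dominates $\fd$, the sum is at most
\begin{equation*}
  (\kappa_\Sigma+\nu)(v^T,jv^T)+c|n_0||v^T|^2.
\end{equation*}
As $v\in\C f_0$, we have $|n_0||v^T|\leq s|v^N|$.
The total error is thus $O(s|v|^2)$.
For small $s$ it is less than $\delta\omega_N(v,J_\fd v)$.
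\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Nearby}}

Let $\epsilon>0$, and let $\Omega$ be the form which Proposition~\ref{Prop_Omega} associates with $\omega_N$.
By Lemma~\ref{Lem_Discriminant}, $\Theta$ can be chosen such that $\Theta+\epsilon\Omega^2$ is positive.
Apply Proposition~\ref{Prop_Lift} to this form and to a $J$--curve $C\subset B_1$ of degree $k\leq m$.
On $C\times C$,
\begin{equation*}
  [\Delta_\Sigma]\cdot[\mathrm{pt}]=k^2,\qquad
  [\Delta_C]\cdot[\mathrm{pt}]=k,\qquad
  [\Delta_\Sigma]\cdot[\Delta_C]=k(2-2g).
\end{equation*}
Together with \eqref{Eq_OmegaSquared} this gives
\begin{equation*}
  0<k(k-1)\lambda+k(2g-2)-(2g(C)-2)+c\,m^2\epsilon.
\end{equation*}
By Lemma~\ref{Lem_Stretch} and Proposition~\ref{Prop_SlopeEmbedded}, if $J$ is sufficiently close to $J_\fd$, then
\begin{equation*}
  \lambda(\fd_C)\leq2g(C)-2+k(2-2g+\lambda)+c\,m\epsilon\leq k^2\lambda+c\,m^2\epsilon.
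\end{equation*}
To conclude, choose first $\lambda$ close to $\lambda(\fd)$ and then $\epsilon$ small.
\qed

\section{Deforming local curves}\label{Sec_WallCrossing}

This section proves Theorem~\ref{Thm_Local} by induction on $m$.
Assume that it holds in all degrees less than $m$, for local curves of every genus.
For $m=1$ this assumption is empty.

Fix $\Sigma$, $N$, $h$, and a number $\lambda$ with
\begin{equation}\label{Eq_Range}
  2h-2>m(2g-2)+m(m-1)\lambda.
\end{equation}
Denote by $\mathcal{U}$ the open set of local curves $(j,\fd)$ of slope less than $\lambda$.
For super-rigid $\fd$ abbreviate
\begin{equation*}
  b(\fd):=\BPS_{m,h}(\fd).
\end{equation*}
It suffices to prove that $b$ vanishes on the super-rigid elements of $\mathcal{U}$.

\subsection{A conservation law}

\begin{prop}\label{Prop_Conservation}
Let $\fd_*\in\mathcal{U}$ and let $\mathcal{V}\subset\mathcal{U}$ be a neighborhood of $\fd_*$.
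There are an almost complex structure $J_*$ on $N$ which agrees with $J_{\fd_*}$ on $B_{1/2}$, a neighborhood $\mathcal{N}$ of $J_*$ in the $C^\infty(B_2)$ topology, a radius $r\in(\frac12,1)$, and a number $W$ with the following property.
For every super-rigid $J\in\mathcal{N}$ denote by $\mathcal{C}(J)$ the set of $J$--curves of degree one with $\|C\|<r$.
Then:
\begin{enumerate}
\item[(1)] For every $C\in\mathcal{C}(J)$ the operator $\fd_C$ is isomorphic to an element of $\mathcal{V}$.
\item[(2)] If $\fd_*$ is invertible, then $\mathcal{C}(J)$ has at most one element.
\item[(3)] $\sum_{C\in\mathcal{C}(J)}b(\fd_C)=W$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\delta\in(0,2)$ be such that $2h-2>m(2g-2)+m(m-1)\lambda+m^2\delta$.
Let $\mathcal{N}_0$ be a neighborhood of $J_{\fd_*}$ whose elements are tamed by $\omega_N$ and satisfy the conclusion of Theorem~\ref{Thm_Nearby}.

Let $J\in\mathcal{N}_0$ and let $C\subset B_1$ be a $J$--curve of degree $k\geq2$ with $m=nk$.
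Then
\begin{equation*}
  n(2g(C)-2)+n(n-1)\lambda(\fd_C)\leq m(2g-2)+m(m-1)\lambda+m^2\delta<2h-2.
\end{equation*}
Since $n<m$, the induction hypothesis gives
\begin{equation}\label{Eq_Higher}
  \BPS_{n,h}(\fd_C)=0\qquad\text{if $\fd_C$ is super-rigid}.
\end{equation}

A $J$--curve $C\subset B_1$ of degree one has genus at most $g$ by Theorem~\ref{Thm_Nearby}.
It has genus at least $g$ because it maps to $\Sigma$ with degree one.
Consider a sequence of such curves for almost complex structures converging to $J_{\fd_*}$.
A subsequence Gromov converges to a stable map of degree one and genus $g$.
The fibers of $N$ contain no closed curves, so this map has exactly one non-constant component, and that component is a section.
Any further components would form trees of constant spheres, which stability excludes.
Hence the subsequence converges smoothly to the graph of an element of $\ker\fd_*$.
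Translation by this element preserves $J_{\fd_*}$, so its graph has normal operator $\fd_*$.
If $\fd_*$ is invertible, then the limit is the zero section, which persists uniquely.
Therefore, after shrinking $\mathcal{N}_0$, (1) and (2) hold for all curves of degree one in $B_1$.

Choose $J_*\in\mathcal{N}_0$ to be a generic perturbation of $J_{\fd_*}$ in the open shell $\{\frac12<|\xi|<1\}$.
By the transversality theorem for simple maps \cite[Chapter 3]{MS}, every simple $J_*$--holomorphic map meeting this shell is unobstructed.
These maps have index zero; hence there are only countably many of them, up to reparametrization.
For every stable map $u$, the value $\|u\|$ is attained on a non-constant component.
Thus $\|u\|$ takes only countably many values in $(\frac12,1)$, and $J_*$ has a gap $r\in(\frac12,1)$.

Let $\mathcal{N}\subset\mathcal{N}_0$ be a path-connected neighborhood of $J_*$ on which $r$ is a gap.
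Then $W:=\BPS_{m,h}(J,r)$ is independent of $J\in\mathcal{N}$.
Assertion (3) follows from Proposition~\ref{Prop_Decomposition} and \eqref{Eq_Higher}.
\end{proof}

\subsection{Crossing a wall}

Denote by $\mathcal{U}^\times\subset\mathcal{U}$ the open, dense subset of invertible operators.

\begin{prop}\label{Prop_Chambers}
The function $b$ extends from the super-rigid elements of $\mathcal{U}$ to a locally constant function on $\mathcal{U}^\times$.
\end{prop}

\begin{proof}
Apply Proposition~\ref{Prop_Conservation} to $\fd_*\in\mathcal{U}^\times$.
Let $\fd$ be super-rigid and sufficiently close to $\fd_*$.
Using a cut-off function on $B_{1/2}$, construct an element of $\mathcal{N}$ which agrees with $J_\fd$ near the zero section.
Perturb it to a super-rigid $J\in\mathcal{N}$.
The zero section persists as a curve $C\in\mathcal{C}(J)$.
If the perturbation is small, then $b(\fd_C)=b(\fd)$ by Proposition~\ref{Prop_Dense}.
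By (2) and (3), $b(\fd)=W$.

Thus $b$ is constant on the super-rigid operators near $\fd_*$.
Since these are dense, the assertion follows.
\end{proof}

\begin{prop}\label{Prop_Wall}
If $\fd_*\in\mathcal{U}$ has a one-dimensional kernel, then it has a neighborhood $\mathcal{V}$ such that $b$ vanishes either everywhere or nowhere on $\mathcal{V}\cap\mathcal{U}^\times$.
\end{prop}

\begin{proof}
Let $\kappa$ span $\ker\fd_*$, normalized such that $\max|\kappa|<\frac12$.
Let $\zeta$ span $\ker\fd_*^*$, and let $a$ be as in \eqref{Eq_UC}.
If $j$ varies, then $a$ stands for its $(0,1)$--part.

Lyapunov--Schmidt reduction yields a real-valued function $f$ near $\fd_*$ which vanishes precisely on the non-invertible operators.
Its derivative in the direction of $a$ is continuous and non-zero at $\fd_*$; say, positive.
Choose a small $\tau_0>0$ and then a small, path-connected neighborhood $\mathcal{V}$ of $\fd_*$.
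For every $\fd\in\mathcal{V}$ the segment $\{\fd+\tau a:|\tau|\leq\tau_0\}$ lies in $\mathcal{U}$, and along it $f$ increases strictly from a negative to a positive value.
Hence every element of $\mathcal{V}\cap\mathcal{U}^\times$ is connected in $\mathcal{U}^\times$ to one of $\fd_*\pm\tau_0a$.
By Proposition~\ref{Prop_Chambers}, $b$ takes only the values
\begin{equation*}
  b_\pm:=b(\fd_*\pm\tau_0a)
\end{equation*}
on $\mathcal{V}\cap\mathcal{U}^\times$.

Suppose that exactly one of these vanishes.
After possibly replacing $a$ by $-a$ and $f$ by $-f$, we have $b_-=0$ and $b_+\neq0$.
Apply Proposition~\ref{Prop_Conservation}.
By (1) and (3), for every super-rigid $J\in\mathcal{N}$ exactly $W/b_+$ curves $C\in\mathcal{C}(J)$ have $b(\fd_C)=b_+$.
We construct a $J$ for which there are more.

Let $M>W/b_+$ be a positive integer.
The sections $s_i:=(i/M)\kappa$ with $1\leq i\leq M$ lie in the interior of $B_{1/2}$, and they are pairwise disjoint over the support of $a$.
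Choose functions $\psi_i$ with compact support in the interior of $B_{1/2}$ such that $\psi_i=1$ near $s_i(\operatorname{supp}a)$ and $\psi_i=0$ near $s_l(\Sigma)$ for $l\neq i$.
Modify $J_*$ on $B_{1/2}$ so that $\pi$ remains holomorphic there, the fibers keep their complex structure, and the equation for holomorphic sections becomes
\begin{equation*}
  \fd_*\xi+\tau\sum_{i=1}^M\psi_i(\xi)\,a(\xi-s_i)=0.
\end{equation*}
For small $\tau>0$ the resulting almost complex structure lies in $\mathcal{N}$.
Each $s_i$ is holomorphic for it, with normal operator $\fd_*+\tau a$.
This operator is invertible, and $b(\fd_*+\tau a)=b_+$.
The $M$ sections therefore persist as distinct curves under a small perturbation to a super-rigid $J\in\mathcal{N}$, and each of them has $b(\fd_C)=b_+$.
This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Local}}

Let $\fd\in\mathcal{U}$ be super-rigid.
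By Proposition~\ref{Prop_Path} there is a path $(\fd_s)_{s\in[0,1]}$ in $\mathcal{U}$, with constant $j$, from $\fd$ to an elementary curve.
We may assume that it is smooth.
Since $\lambda>\lambda(\fd)\geq g-1$, \eqref{Eq_Range} implies that $2h-2>m(m+1)(g-1)$.
Hence $b(\fd_1)=0$ by Proposition~\ref{Prop_Elementary}.

We claim that the path can be chosen such that $\dim\ker\fd_s\leq1$ for all $s$.
By \eqref{Eq_UC} and compactness, there is a finite-dimensional space $\mathcal{A}$ of zeroth order terms with the following property.
For every $s$, every small $a'\in\mathcal{A}$, and all non-zero $\kappa\in\ker(\fd_s+a')$ and $\zeta\in\ker(\fd_s+a')^*$, some $a\in\mathcal{A}$ has $\inner{a\kappa}{\zeta}_{L^2}\neq0$.

Let $k\geq2$.
By Lyapunov--Schmidt reduction, the set of $(s,a')$ with $\dim\ker(\fd_s+a')=k$ is locally the zero set of a smooth map to $\mathrm{Hom}(\ker,\operatorname{coker})$.
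Its derivative along $\mathcal{A}$, paired with any non-zero $\zeta$, is onto the dual of the kernel.
Hence this set is contained in a countable union of submanifolds of codimension at least two, and its projection to $\mathcal{A}$ has measure zero.
Choose a small $a'$ outside these projections for all $k\geq2$.
Replace $\fd_s$ by $\fd_s+a'$, and join the new end points to the old ones by segments of invertible operators.
This proves the claim.

By Propositions~\ref{Prop_Chambers} and~\ref{Prop_Wall}, every point of the path has a neighborhood on whose invertible elements $b$ vanishes either everywhere or nowhere.
Since $\mathcal{U}^\times$ is dense, overlapping neighborhoods are of the same type.
As $b(\fd_1)=0$, it follows that $b(\fd)=0$.
\qed

\section{Calabi--Yau and Fano classes in symplectic \texorpdfstring{$6$}{6}--manifolds}

\subsection{Embedded curves}

Assume the situation of Theorem~\ref{Thm_Main}.
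In case (2) denote by $J_0$ the complex structure of $X$.
For a curve $C$ abbreviate $d_C:=d([C])$.

\begin{prop}\label{Prop_Embedded}
There is a universal constant $c_0$ for which the following holds.
Let $D,\delta>0$.
If $J$ is sufficiently $C^1$--close to $J_0$, then every $J$--curve $C$ with $d_C\leq D$ satisfies
\begin{equation*}
  2g(C)-2\leq d_C^2-3d_C+\delta.
\end{equation*}
If, moreover, $c_1([C])=0$, then $\lambda(\fd_C)\leq d_C^2+\delta$.
\end{prop}

\begin{proof}
By Proposition~\ref{Prop_SlopeEmbedded} it suffices to prove the first inequality and to verify \eqref{Eq_Planes} for a form with $\int_C\varpi\leq3d_C+\delta$.

\emph{Case (1).}
After scaling, $r=1$.
The form $\omega$ is harmonic and has constant length.
Hence the Weitzenb\"ock formula gives $|\nabla^{\mathrm{LC}}J_0|^2\leq c|\mathrm{Rm}|$.
The curvature and the torsion of the unitary connection $\nabla:=\nabla^{\mathrm{LC}}-\frac12J_0\nabla^{\mathrm{LC}}J_0$ are therefore bounded by universal constants.

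Set $w(x,y):=-\exp_x^{-1}(y)$.
For $|w|\leq\frac12$, Jacobi field estimates give a universal bound for $\nabla w$ and a universal constant in \eqref{Eq_AlmostHolomorphic}.
Hence there is a universal $\Lambda$ for which Proposition~\ref{Prop_Omega} holds and \eqref{Eq_Planes} is satisfied with $\varpi=6\Lambda\omega$.
Set $c_0:=2\Lambda$, so that $\int_C\varpi=3d_C$.

The form $\omega_1+\omega_2$ is positive and of type $(1,1)$.
Thus $\Omega\wedge(\omega_1+\omega_2)\geq0$ on product planes, and
\begin{equation*}
  \Theta:=\Omega\wedge\bigl(\Omega+\Lambda(\omega_1+\omega_2)\bigr)
\end{equation*}
is positive.
With $a:=\int_C\omega$, Proposition~\ref{Prop_Lift} gives
\begin{equation*}
  0<4\Lambda^2a^2-6\Lambda a+2-2g(C)=d_C^2-3d_C+2-2g(C).
\end{equation*}

\emph{Case (2).}
Normalize $\omega$ such that lines have area one, and use the Chern connection of the induced metric.
It is torsion-free.
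On $\bP^n$, for every unit vector $f$,
\begin{equation*}
  \frac i{2\pi}\inner{F(v,J_0v)f}{f}=\Bigl(1+\frac{|\inner vf|^2}{|v|^2}\Bigr)\omega(v,J_0v).
\end{equation*}
Curvature decreases in holomorphic subbundles.
Hence \eqref{Eq_Planes} holds on $X$ with $\varpi=(3+\epsilon)\omega$ for every $\epsilon>0$.

Define $-w(x,y)$ to be the orthogonal projection to $T_xX$ of the coordinate of $y$ in the affine chart of $\bP^n$ centered at $x$.
This is holomorphic in $y$, so $Z$ is the holomorphic blow-up of the diagonal.
Assigning to two points their secant line defines a holomorphic map from $Z$ to the Grassmannian of lines in $\bP^n$.
Denote by $\sigma_2$ the average over the unitary group of the Schubert cycles of lines which meet a linear subspace of codimension three.
This is a smooth, closed $4$--form, and it is non-negative on complex planes.
It represents $c_1(\mathcal{S}^*)^2-c_2(\mathcal{S}^*)$, where $\mathcal{S}$ is the tautological bundle.

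The Chern roots of the pullback of $\mathcal{S}^*$ to $Z$ are $[\omega_1]$ and $[\omega_2]-[E]$.
Therefore, the pullback $\Theta$ of $\sigma_2$ satisfies
\begin{equation*}
  \int_{C\times C}\iota^*\Theta=\bigl(2d_C^2-4d_C+2-2g(C)\bigr)-\bigl(d_C^2-d_C\bigr)=d_C^2-3d_C+2-2g(C).
\end{equation*}
Product planes are complex, so $\Theta+\epsilon\Omega^2$ is positive for every $\epsilon>0$.
The genus bound follows from Proposition~\ref{Prop_Lift} and \eqref{Eq_OmegaSquared} with $\epsilon$ small.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm_Main}}

Let $A$ be a Calabi--Yau class with $\BPS_{A,h}(X,\omega)\neq0$.
Then $\omega(A)>0$.
Denote by $m_0$ the divisibility of $A$ modulo torsion, and let $\delta>0$.
By Theorem~\ref{Thm_Wendl} there is a super-rigid $J$, compatible with $\omega$, to which Proposition~\ref{Prop_Embedded} applies with $D=d$.
By Proposition~\ref{Prop_Decomposition} there are a $J$--curve $C$ and $m\leq m_0$ with $m[C]=A$ and $\BPS_{m,h}(\fd_C)\neq0$.
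By Theorem~\ref{Thm_Local}, and since $d=md_C$,
\begin{equation*}
  2h-2\leq m(d_C^2-3d_C+\delta)+m(m-1)(d_C^2+\delta)\leq d^2-3d+m_0^2\delta.
\end{equation*}
Letting $\delta\to0$ proves that $h\leq\frac12(d-1)(d-2)$.

Let $A$ be a Fano class.
For $J$ in a residual set of compatible almost complex structures, $\BPS_{A,h}(X,\omega;\gamma_1,\ldots,\gamma_\Lambda)$ is a signed count of embedded $J$--holomorphic curves of class $A$ and genus $h$ subject to incidence conditions; see \cite[Theorem 1.5]{Zin} and \cite[Section 1]{DW1}.
If this number is non-zero, then there are such curves for $J$ arbitrarily close to $J_0$.
The bound follows from Proposition~\ref{Prop_Embedded}.
\qed

\subsection{Proof of Proposition~\ref{Prop_Sharp}}

Let $X$ be the $\bP^1$--bundle over $\bP^2$ which compactifies the total space of $\mathcal{O}(-3)$.
Denote by $S\cong\bP^2$ the zero section, by $S_\infty$ the divisor at infinity, and by $H$ the pullback of the hyperplane class.
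Let $\ell$ be the class of a line in $S$.
Then $c_1(\ell)=0$.

The cone of curves of $X$ is generated by $\ell$ and the class of a fiber, and $H+S_\infty$ has degree one on both.
Hence $H+S_\infty$ is ample.
Since $X$ is smooth and toric, it is very ample.

The ray spanned by $\ell$ is extremal, and $S\cdot\ell=-3$.
Therefore, every stable map of class $d\ell$ lies in $S$, and $\BPS_{d\ell,g}(X,\omega)$ is the corresponding invariant of local $\bP^2$.
For $g=\frac12(d-1)(d-2)$ this invariant equals $\pm\frac12(d+1)(d+2)$, as predicted by Katz, Klemm, and Vafa \cite{KKV} and proved in \cite[Section 6]{Peng} and \cite[Section 5]{GZ}.
\qed

\begin{thebibliography}{LLPZ26}
\raggedright

\bibitem[BP08]{BP} J.~Bryan and R.~Pandharipande, \emph{The local Gromov--Witten theory of curves}, J. Amer. Math. Soc. 21 (2008).

\bibitem[Dem96]{Dem} J.-P.~Demailly, \emph{Effective bounds for very ample line bundles}, Invent. Math. 124 (1996).

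\bibitem[DIW21]{DIW} A.~Doan, E.-N.~Ionel, and T.~Walpuski, \emph{The Gopakumar--Vafa finiteness conjecture}, arXiv:2103.08221.

\bibitem[DW19]{DW1} A.~Doan and T.~Walpuski, \emph{Counting embedded curves in symplectic $6$--manifolds}, Comment. Math. Helv. 98 (2023).

\bibitem[DW21]{DW2} A.~Doan and T.~Walpuski, \emph{Castelnuovo's bound and rigidity in almost complex geometry}, Adv. Math. 379 (2021).

\bibitem[GV98]{GV} R.~Gopakumar and C.~Vafa, \emph{M--theory and topological strings II}, arXiv:hep-th/9812127.

\bibitem[GZ12]{GZ} S.~Guo and J.~Zhou, \emph{Gopakumar--Vafa BPS invariants, Hilbert schemes and quasimodular forms. I}, arXiv:1208.3270.

\bibitem[IP18]{IP} E.-N.~Ionel and T.~H.~Parker, \emph{The Gopakumar--Vafa formula for symplectic manifolds}, Ann. of Math. 187 (2018).

\bibitem[KKV99]{KKV} S.~Katz, A.~Klemm, and C.~Vafa, \emph{M--theory, topological strings and spinning black holes}, Adv. Theor. Math. Phys. 3 (1999).

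\bibitem[LP07]{LP} J.~Lee and T.~H.~Parker, \emph{A structure theorem for the Gromov--Witten invariants of K\"ahler surfaces}, J. Differential Geom. 77 (2007).

\bibitem[LLPZ26]{LLPZ} C.~Li, Z.~Liu, A.~Perry, and X.~Zhao, \emph{Generalized Bogomolov--Gieseker inequalities via Frobenius}, arXiv:2610.18595.

\bibitem[Liu24]{Liu} Z.~Liu, \emph{Castelnuovo bound for curves in projective $3$--folds}, arXiv:2407.20161.

\bibitem[LR22]{LR} Z.~Liu and Y.~Ruan, \emph{Castelnuovo bound and higher genus Gromov--Witten invariants of quintic $3$--folds}, arXiv:2210.13411.

\bibitem[MS12]{MS} D.~McDuff and D.~Salamon, \emph{$J$--holomorphic curves and symplectic topology}, second edition, American Mathematical Society, 2012.

\bibitem[NS65]{NS} M.~S.~Narasimhan and C.~S.~Seshadri, \emph{Stable and unitary vector bundles on a compact Riemann surface}, Ann. of Math. 82 (1965).

\bibitem[Par16]{Par1} J.~Pardon, \emph{An algebraic approach to virtual fundamental cycles on moduli spaces of pseudo-holomorphic curves}, Geom. Topol. 20 (2016).

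\bibitem[Par23]{Par2} J.~Pardon, \emph{Universally counting curves in Calabi--Yau threefolds}, arXiv:2308.02948.

\bibitem[Pen04]{Peng} P.~Peng, \emph{A simple proof of Gopakumar--Vafa conjecture for local toric Calabi--Yau manifolds}, arXiv:math/0410540.

\bibitem[Wen23]{Wen} C.~Wendl, \emph{Transversality and super-rigidity for multiply covered holomorphic curves}, Ann. of Math. 198 (2023).

\bibitem[Zha26a]{Zh1} Z.~Zhang, \emph{Area bounds for the genus and total curvature of simple pseudoholomorphic curves}, arXiv:2611.39204.

\bibitem[Zha26b]{Zh2} Z.~Zhang, \emph{Genus localization and geometric rigidity of pseudoholomorphic curves}, arXiv:2612.09782.

\bibitem[Zin11]{Zin} A.~Zinger, \emph{A comparison theorem for Gromov--Witten invariants in the symplectic category}, Adv. Math. 228 (2011).

\end{thebibliography}

\end{document}
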